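\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newcommand{\pt}{\partial}
\newcommand{\rre}{{\mathbb R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\M}{{\mathcal M}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title[Cubic NLS with trapping and moving potentials]{
Modified scattering for large solutions\\
of the cubic nonlinear Schr\"odinger equation\\
with trapping and moving potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent
{\bf Abstract.}
We study the defocusing cubic Schr\"odinger equation on the line with finitely many potentials moving at distinct constant velocities. Each potential may be any nonnegative short range measure, such as a row of delta barriers. It may also contain a well which produces neither a bound state nor a resonance. We prove that every solution of finite energy and variance stays bounded in $H^1$ and converges in $L^2$, at a polynomial rate, to a free profile with a logarithmic phase correction. No smallness, repulsivity or integrability is used. The proof rests on a monotonicity formula for the time integrated density and on an equipartition estimate for the pseudo-conformal energy.

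\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{NLS}
i\pt_tu+\frac12\pt_x^2u-\sum_{k=1}^NV_k(x-c_kt)u=\lambda|u|^2u,\qquad x\in\rre,
\end{equation}
where $\lambda>0$, the velocities $c_1,\dots,c_N$ are distinct, and the $V_k$ are localized real measures.

With one delta potential at rest, (\ref{NLS}) models a wave guide with a point defect, see Goodman-Holmes-Weinstein \cite{GHW}. Several defects at rest form a resonator, which traps classical trajectories. For $N\ge2$ the linear part of (\ref{NLS}) is the charge transfer model studied by Yajima \cite{Y} and Graf \cite{G}, and the energy is not conserved.

We ask whether every solution of (\ref{NLS}) approaches a profile
\begin{equation}\label{ap}
u_{ap}(t,x)=t^{-1/2}W\Big(\frac xt\Big)
\exp\Big(\frac{ix^2}{2t}-i\lambda\Big|W\Big(\frac xt\Big)\Big|^2\log t-\frac{i\pi}4\Big)
\end{equation}
as $t\to\infty$. For the repulsive delta potential, Segata \cite{S} constructed a solution converging to a prescribed small profile of this form. Our question is the converse one, asymptotic completeness, for data of any size.

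We first recall what is known without a potential. The cubic power separates short range from long range scattering, by Barab \cite{B} and Tsutsumi-Yajima \cite{TY}. For small data, the final state problem was solved by Ozawa \cite{O} and the initial value problem by Hayashi-Naumkin \cite{HN}. Kawamoto-Mizutani \cite{KM} solved the final state problem for large data. For large initial data in a weighted space, (\ref{ap}) was obtained by Deift-Zhou \cite{DZ1} through inverse scattering, and this method tolerates small perturbations of the equation \cite{DZ2}. The weight cannot be dropped, see Chen \cite{Ch}. Georgiev-Ozawa \cite{GO} gave a direct argument for large data, which assumes the decay $\|u(t)\|_{L^\infty}\lesssim t^{-1/2}$ and uses a phase defined through the solution.

With a potential at rest, small solutions were analyzed by Naumkin \cite{N}, Germain-Pusateri-Rousset \cite{GPR} and Chen-Pusateri \cite{CP}, and by Masaki-Murphy-Segata \cite{MMS} for the repulsive delta potential. Polneau \cite{P} treats resonant potentials on long time intervals. Even solutions of the delta model are accessible to inverse scattering, see Deift-Park \cite{DP} for the focusing case.

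Large solutions with a potential have mostly been studied for nonlinearities $|u|^{p-1}u$ with $p>5$. In this range Banica-Visciglia \cite{BV} and Lafontaine \cite{L1} proved scattering when the potential is repulsive, that is, $V=q\delta$ with $q>0$, or $V\ge0$ and $xV'\le0$. Hong \cite{H} asked, in three dimensions, whether repulsivity is really needed, and a weakly trapping example is treated in \cite{L2}. For a general localized potential on the line, Soffer-Stewart \cite{SS} split the solution into a free wave and a weakly localized remainder. We know of no published result giving (\ref{ap}) for large data with a trapping potential, or for $N\ge2$ even with small data.

We call a finite real Borel measure $V$ \emph{short range} if outside a bounded interval it is a function with $V(x)=O(|x|^{-4})$. We call it \emph{admissible} if in addition
\begin{equation}\label{adm}
2V=w'+w^2+\gamma\delta_{x_0},\qquad (x-x_0)w(x)\le0,
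\end{equation}
for some $x_0\in\rre$, some $\gamma>0$, and some function $w$ of bounded variation with $w(x)=O(|x|^{-3})$. The case $w=0$ is the repulsive delta potential. We show in Section 4 that every nonzero short range measure $V\ge0$ is admissible, whatever its shape. Let $\Sigma=\{f\in H^1(\rre);\ xf\in L^2(\rre)\}$.

\begin{thm}\label{main}
There is an absolute constant $\alpha>0$ for which the following holds. Let $\lambda>0$, let $V_1,\dots,V_N$ be admissible and let $c_1,\dots,c_N$ be distinct. There is $T_0\ge1$, depending only on the $V_k$ and $c_k$, such that for every $t_0\ge T_0$ and $u_0\in\Sigma$ equation (\ref{NLS}) has a unique solution
\[
u\in C([t_0,\infty);L^2)\cap L^\infty_{loc}([t_0,\infty);H^1),\qquad u(t_0)=u_0 .
\]
Moreover there is a unique $W\in L^2\cap L^4$ such that, for $t\ge t_0$,
\begin{gather}
\|u(t)\|_{H^1}+t^{-1}\|xu(t)\|_{L^2}+t^{1/4}\|u(t)\|_{L^4}\le C,\label{bd}\\
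\|u(t)-u_{ap}(t)\|_{L^2}\le Ct^{-\alpha},\label{ac}
\end{gather}
where $u_{ap}$ is given by (\ref{ap}). The constant $C$ depends on $u_0$ only through a bound for $\|u_0\|_\Sigma$.
\end{thm}

For a potential at rest with at most one well, we obtain a spectral criterion. Put $H=-\frac12\pt_x^2+V$. A zero resonance is a nonzero bounded solution of $Hf=0$.

\begin{thm}\label{static}
Let $\lambda>0$, $N=1$, $c_1=0$, and let $V=V_1$ be short range.

{\rm(i)} If $V\ge0$ and $V\ne0$, then every solution with $u(0)\in\Sigma$ satisfies (\ref{bd}) and (\ref{ac}) for $t\ge1$.

{\rm(ii)} Suppose that $V\le0$ on a bounded interval, possibly a single point, that $V\ge0$ elsewhere, and that $H$ has no zero resonance. Then the same conclusion holds if and only if $H$ has no negative eigenvalue.
\end{thm}

\begin{rem}
An $H^1$ solution which starts in $\Sigma$ before the time $T_0$ remains in $\Sigma$, so Theorem \ref{main} describes it as well. For $V=q\delta$ with $q>0$ the distorted Fourier transform ${\mathcal F}_q$ is unitary. We may then write $W={\mathcal F}_q[\phi_+]$, and (\ref{ap}) takes the form used in \cite{S}.
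\end{rem}

\begin{rem}
The exponent $\alpha$ is small, and we do not prove the decay $t^{-1/2}$ in $L^\infty$. We also do not treat zero resonances, or potentials with several wells that fail (\ref{adm}).
\end{rem}

The first main step of the proof is local decay. The virial identity with an increasing weight $a$ contains the term $-\int aV'|u|^2dx$, which has no sign when $V$ has two humps. We therefore use no weight. We integrate the momentum law in time and read it as an ordinary differential system for $\rho(x)=\int|u(t,x)|^2dt$:
\[
\frac14\rho''=K+V\rho-Y,\qquad Y'=V\rho',\qquad (\rho')^2\le4\rho K .
\]
The nonlinearity enters only through a nonnegative contribution to $K$. The quantity
\[
\frac18\Big(\frac{\rho'}\rho\Big)^2-\frac Y\rho
\]
is nondecreasing wherever $\rho$ is increasing, regardless of $V$. It plays a role similar to that of Almgren's frequency function. From it we deduce that the local energy near each potential, integrated over $[T,\infty)$, is $O(T^{-1/2})$. The pseudo-conformal law of Ginibre-Velo \cite{GV} then gives the same bound as in the free case \cite{TY,GO}, namely
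\[
F(T)=\int_T^\infty t^{-2}\|(x+it\pt_x)u(t)\|_{L^2}^2\,dt<\infty .
\]

To reach the explicit phase in (\ref{ap}) we need a rate of decay for $F$. The second main step is the inequality
\[
F(2T)\le C_0\big(F(T)-F(2T)+T^{-1/10}\big)
\]
with an absolute constant $C_0$, which is iterated as in Widman's hole filling argument \cite{W}. It holds because the fluctuating part of the nonlinear energy is controlled, on average in time, by the kinetic energy. We prove this with a localized form of the interaction Morawetz identity of Planchon-Vega \cite{PV} and Colliander-Grillakis-Tzirakis \cite{CGT}. The local mean of the density is subtracted, as in the pressure estimates for compressible fluids \cite{Li}. Since $t^{1/2}|u|$ is not known to be bounded, the length of the localization is adapted to the local amplitude.

We write $\jb x=\sqrt{1+x^2}$, $a_\pm=\max(\pm a,0)$, $\|\cdot\|_p$ for the norm of $L^p(\rre)$, and $J=x+it\pt_x$. The notation $A\lesssim B$ means $A\le CB$, and the dependence of $C$ is specified in each section. Replacing $u$ by $\sqrt\lambda u$, we assume that $\lambda=1$.

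Section 2 contains the local decay estimates. In Section 3 we prove the decay of $F$. In Section 4 we construct $W$ and prove both theorems. The equipartition estimate, Lemma \ref{equi}, is proved in the Appendix.

\section{Local Decay Estimates}

Until the limiting argument of Section 4, the admissible potentials $V_k$ are smooth with bounded derivatives and $u_0$ is a Schwartz function. Then $u$ is global, smooth and rapidly decreasing in $x$. Let $x_k,\gamma_k,w_k$ be the data in (\ref{adm}) for $V_k$, and fix $R_0\ge1$ such that the decay bounds for $V_k$ and $w_k$ hold for $|x|\ge R_0$. In this section, $T_0$ and all constants depend only on $N,c_k,x_k,\gamma_k,R_0$, the constants in the decay bounds, and a bound for the total variation of $w_k$.

In the frame of the $k$-th potential we use
\[
u_k(t,\xi)=e^{-ic_k\xi-ic_k^2t/2}u(t,\xi+c_kt).
\]
It solves (\ref{NLS}) with the velocities $c_l-c_k$, and
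\begin{equation}\label{gal}
|(\xi+it\pt_\xi)u_k(t,\xi)|=|Ju(t,\xi+c_kt)| .
\end{equation}
We also define $v$ and $n$ by
\[
u(t,x)=t^{-1/2}e^{\frac{ix^2}{2t}-\frac{i\pi}4}v(t,x/t),\qquad n=|v|^2 .
\]
Then $\|v\|_2=\|u_0\|_2$, $\|v_y\|_2=\|Ju\|_2$, $\|n\|_2^2=t\|u\|_4^4$, and
\begin{equation}\label{v}
iv_t+\frac1{2t^2}v_{yy}=Uv+\frac1tnv,\qquad U(t,y)=\sum_kV_k(t(y-c_k)).
\end{equation}
The pseudo-conformal energy is
\[
G(t)=D(t)+\|n\|_2^2,\qquad D(t)=t^{-1}\|v_y\|_2^2+2t\int Un\,dy .
\]

\begin{lem}\label{pc}
If $T_0$ is large, then $D(t)\gtrsim t^{-1}\|v_y\|_2^2$ for $t\ge T_0$. Moreover
\begin{equation}\label{Gid}
G'(t)=-t^{-2}\|v_y\|_2^2-2\sum_k\int\xi V_k(\xi)\,\pt_\xi|u_k|^2\,d\xi .
\end{equation}
\end{lem}

\noindent
{\bf Proof of Lemma \ref{pc}.}
Let $f=e^{-ix^2/2t}u$ and $\tilde w_k=w_k(x-c_kt)$. By (\ref{adm}),
\begin{gather*}
t^{-1}D={\mathcal Q}-2\sum_{k<l}\int\tilde w_k\tilde w_l|f|^2dx,\\
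{\mathcal Q}=\Big\|f_x-\sum_k\tilde w_kf\Big\|_2^2+\sum_k\gamma_k|f(x_k+c_kt)|^2 .
\end{gather*}
Since the $w_k$ are integrable, an integrating factor gives $|f(x)|^2\lesssim\jb{x-c_kt}{\mathcal Q}$ for every $k$. Hence $\|\tilde w_kf\|_2^2\lesssim{\mathcal Q}$, so that $t^{-2}\|v_y\|_2^2=\|f_x\|_2^2\lesssim{\mathcal Q}$. The same pointwise bound shows that the cross terms are $O(t^{-2}{\mathcal Q})$. This proves the first claim.

The Hamiltonian of (\ref{v}) is $G/2t$, so only its explicit dependence on $t$ contributes to its derivative. This gives $G'=-t^{-2}\|v_y\|_2^2+2\int(U+tU_t)n\,dy$. The last integral equals $\sum_k\int(\xi V_k)'|u_k|^2d\xi$, and (\ref{Gid}) follows. $\qquad\qed$

\vskip3mm

The main result of this section is the following.

\begin{prop}\label{loc}
Let $t_0\ge T_0$ with $T_0$ large, and put $\Gamma=\|u_0\|_2^2+G(t_0)$. For $t_0\le T\le T'$ and every $k$,
\begin{gather}
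T^{-1}\|v_y(T)\|_2^2+\|n(T)\|_2^2+\int_{t_0}^\infty t^{-2}\|v_y\|_2^2dt\lesssim\Gamma,\label{a1}\\
\int_T^\infty\!\!\int\Big(\frac{|\pt_\xi u_k|^2}{\jb\xi^2}+\frac{|u_k|^2}{\jb\xi^4}+|V_k||u_k|^2\Big)d\xi dt\lesssim\Gamma T^{-1/2},\label{a2}\\
\Big|G(T')-G(T)+\int_T^{T'}t^{-2}\|v_y\|_2^2dt\Big|\lesssim\Gamma T^{-1/2}.\label{a3}
\end{gather}
\end{prop}

We derive it from a lemma on ordinary differential equations.

\begin{lem}\label{ode}
Let $V$ be smooth and admissible with $x_0=0$. There is $L_0$ with the following property. Let $L\ge L_0$ and $A>0$, and let $\rho\ge0$, $K\ge0$ and $Y$ be smooth functions on $[-L,L]$ such that
\begin{equation}\label{sys}
\frac14\rho''=K+V\rho-Y,\qquad Y'=V\rho',\qquad(\rho')^2\le4\rho K,
\end{equation}
and $K(\pm L)+|Y(\pm L)|\le A^2$. Then for $|x|\le L$,
\[
\jb x^{-1}\rho(x)+|\rho'(x)|+\int_{-|x|}^{|x|}K\lesssim A^2\jb x .
\]
\end{lem}

\noindent
{\bf Proof of Lemma \ref{ode}.}
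We choose below a constant $\mu\ge1$, then $R\ge\max(2R_0,\mu)$, and we take $L_0=R$. Constants do not depend on $\mu$ or $R$ until these have been fixed. Put
\[
B^2=\sup_{R\le|x|\le L}\Big(\frac{\rho}{x^2}+\frac{|\rho'|}{|x|}\Big),\qquad a=A+\frac BR,\qquad\Lambda=\mu Ra .
\]
From $Y'=V\rho'$ we get $|Y|\lesssim a^2$ for $R\le|x|\le L$. We work on $[-L,0]$. The same arguments apply on $[0,L]$ by reflection.

\emph{Step 1: adding a zero energy solution.}
The function $\phi(x)=\exp\int_{-\infty}^xw$ satisfies $\phi''=2V\phi$, $\phi'\ge0$ and $1\le\phi\lesssim1$ for $x<0$. By the Cauchy-Schwarz inequality, the triple
\[
\tilde\rho=\rho+\Lambda^2\phi^2,\qquad\tilde K=K+\Lambda^2(\phi')^2,\qquad\tilde Y=Y+\tfrac12\Lambda^2(\phi')^2
\]
again satisfies (\ref{sys}). Let
\[
r=\sqrt{\tilde\rho}\ge\Lambda,\qquad h=\frac{r'}r,\qquad\Pi=\frac{\tilde K}{\tilde\rho}-h^2\ge0,\qquad\zeta=\frac12h_+^2-\frac{\tilde Y}{\tilde\rho}.
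\]
A direct computation from (\ref{sys}) gives
\begin{gather}
r''\ge2Vr+\frac{(r')^2-2\tilde Y}r,\qquad\frac14\tilde\rho''\ge(V+\zeta)\tilde\rho,\label{r}\\
h'=2V+2\Pi+2\zeta-h_+^2,\qquad\zeta'=2h_+\Pi+2h_-(V+\zeta).\label{hz}
\end{gather}

\emph{Step 2: the interval $[-L,-R]$.}
Here $|\tilde Y|\le C_1^2a^2/2$ for some constant $C_1\ge1$, and
\[
\int_{-L}^{-R}|V|r\lesssim BR^{-2}+\Lambda R^{-3}\lesssim a .
\]
We have $r'(-L)\ge-A$. By (\ref{r}), $r''\ge-2|V|r$ wherever $r'\le-C_1a$. Therefore
\begin{equation}\label{slope}
r'\ge-Ca\qquad\text{on }[-L,-R].
\end{equation}

\emph{Step 3: the interval $[-R,0]$.}
Let $\beta=(w-h)_+$ and $g=\zeta_-$. Step 2 gives $\beta(-R)\lesssim(\mu R)^{-1}$ and $g(-R)\lesssim(\mu R)^{-2}$. Since $w\ge0$, we have $h_-\le\beta$ everywhere, and $h_+\le w$ where $\beta>0$. Thus $w'=2V-w^2$ and (\ref{hz}) imply that almost everywhere
\[
\beta'\le2g,\qquad g'\le2\beta(|V|+g).
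\]
As long as $\beta\le1/R$, it follows that
\begin{gather*}
g(x)\lesssim(\mu R)^{-2}+\int_{-R}^x|V|\beta,\\
\beta(x)\lesssim(\mu R)^{-1}+\int_{-R}^x|s||V(s)|\beta(s)\,ds .
\end{gather*}
Gronwall's inequality gives $\beta\le C_2(\mu R)^{-1}$ with $C_2\ge1$. We fix $\mu=2C_2$. By continuity,
\begin{equation}\label{cone}
h\ge w-\frac1R,\quad g\lesssim1\quad\text{on }[-R,0),\qquad g\lesssim R^{-2}\quad\text{on }[-R,-R/2].
\end{equation}

\emph{Step 4: matching at the origin.}
Because $(\phi^2)'=2w\phi^2$, (\ref{cone}) and its reflection give
\[
2w(0-)\rho(0)-\frac CR(\rho(0)+\Lambda^2)\le\rho'(0)\le2w(0+)\rho(0)+\frac CR(\rho(0)+\Lambda^2).
\]
As $V$ has no atom, $w(0-)-w(0+)=\gamma>0$. For large $R$ we conclude that $\rho(0)+|\rho'(0)|\lesssim\Lambda^2$. The inequalities $h\ge-1/R$ and (\ref{slope}) then yield
\[
r(x)\lesssim a(R+|x|)\qquad\text{on }[-L,0].
\]

Next, $\tilde\rho''\ge-Ca^2$ on $[-L,-R/2]$. For $x\le-R$ this follows from (\ref{sys}), and for $x\ge-R$ from (\ref{r}) and (\ref{cone}). Taylor's formula between $x$ and $x/2$ gives $\tilde\rho'(x)\le Ca^2|x|$ for $x\le-R$, while (\ref{slope}) gives $\tilde\rho'(x)\ge-Ca^2|x|$. The term $\Lambda^2(\phi^2)'$ obeys the same bounds. Hence $B\le Ca=C(A+B/R)$ with $C$ independent of $R$. We fix $R$ large and obtain $B+a\lesssim A$.

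On $[-R,0]$ we now have $\tilde\rho''\ge-C(1+|V|)A^2$, and $|\tilde\rho'|\lesssim A^2$ at both endpoints. So $|\rho'|\lesssim A^2$ on this interval too. The bounds for $\rho$ and $\rho'$ are proved. They imply $|Y|\lesssim A^2$, and the bound for $K$ follows by integrating the first equation in (\ref{sys}). $\qquad\qed$

\vskip3mm
\noindent
{\bf Proof of Proposition \ref{loc}.}
Suppose first that $T'\le2T$, and put $\Gamma'=\|u_0\|_2^2+\sup_{[T,T']}G$. Fix $k$ and let $S=\{|\xi-x_k|\le2\sqrt T\}$. By Lemma \ref{pc} and (\ref{gal}), for $T\le t\le T'$,
\begin{equation}\label{S}
\int_S(|\pt_\xi u_k|^2+|u_k|^4)d\xi\lesssim\frac{\Gamma'}T,\qquad
\|u\|_\infty^2\le\frac{\|u\|_2\|Ju\|_2}t\lesssim\frac{\Gamma'}{\sqrt T}.
\end{equation}
The momentum density $j_k=\im(\bar u_k\pt_\xi u_k)$ satisfies
\[
\pt_tj_k+\pt_\xi\Big(|\pt_\xi u_k|^2+\frac12|u_k|^4-\frac14\pt_\xi^2|u_k|^2\Big)=-|u_k|^2\pt_\xi(V_k+\tilde V),
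\]
where the sum $\tilde V$ of the other potentials is $O(T^{-4})$ on $S$. Define
\begin{gather*}
\rho=\int_T^{T'}|u_k|^2dt,\qquad K_0=\int_T^{T'}\Big(|\pt_\xi u_k|^2+\frac12|u_k|^4\Big)dt,\\
E(\xi)=\int_{x_k}^\xi\Big(j_k(T')-j_k(T)+\int_T^{T'}|u_k|^2\pt_\xi\tilde V\,dt\Big).
\end{gather*}
By (\ref{S}) and an integration by parts in the last term, $E_0=\sup_S|E|\lesssim\Gamma'T^{-1/2}$. Put
\[
K=K_0+E+E_0\ge K_0,\qquad Y=K+V_k\rho-\frac14\rho''.
\]
The momentum law says that $Y'=V_k\rho'$, and $(\rho')^2\le4\rho K_0$ by the Cauchy-Schwarz inequality. Thus (\ref{sys}) holds on $S$.

We have $\int_SK\lesssim\Gamma'$ and $\int\rho\le\Gamma'T$. So there is $L\in[\sqrt T,2\sqrt T]$ with $K(x_k\pm L)\lesssim\Gamma'T^{-1/2}$. Consider either of the two intervals $\sqrt T\le|\xi-x_k|\le2\sqrt T$. The average of $Y$ against a bump function adapted to it is $O(\Gamma'T^{-1/2})$, as we see by moving both derivatives from $\rho$ to the bump. The oscillation of $Y$ there is at most $\int|V_k||\rho'|\lesssim\Gamma'T^{-3/2}$. Hence Lemma \ref{ode}, translated to $x_k$, applies with $A^2=C\Gamma'T^{-1/2}$. It gives
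\begin{equation}\label{dy}
\int\Big(\frac{K_0}{\jb\xi^2}+\frac\rho{\jb\xi^4}+|V_k|\rho+|\xi V_k\rho'|\Big)d\xi\lesssim\Gamma'T^{-1/2},
\end{equation}
with the integral taken over $|\xi-x_k|\le\sqrt T$. Outside this set, the last two terms of the integrand are bounded by a multiple of the first two. These contribute $O(\Gamma'T^{-1})$, by (\ref{gal}) and Lemma \ref{pc}. So (\ref{dy}) holds with the integral over $\rre$.

We insert (\ref{dy}) into (\ref{Gid}) and sum over dyadic time intervals:
\[
G(t)+\int_{t_0}^ts^{-2}\|v_y\|_2^2ds\le G(t_0)+Ct_0^{-1/2}\Big(\|u_0\|_2^2+\sup_{[t_0,t]}G\Big).
\]
If $CT_0^{-1/2}\le1/2$, this gives $\sup G\lesssim\Gamma$ and (\ref{a1}). Summing (\ref{dy}) once more, we obtain (\ref{a2}) and (\ref{a3}). $\qquad\qed$

\section{Decay of the Kinetic Energy}

From now on $\lesssim$ involves only absolute constants. We write $C_u$ for constants which may also depend on $t_0$, on a bound for $\|u_0\|_\Sigma$, and on the parameters listed at the start of Section 2.

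\begin{prop}\label{rate}
There is an absolute constant $\alpha\in(0,1/40)$ such that for $t_0\le t\le t'$,
\begin{equation}\label{rt}
\|v_y(t)\|_2^2\le C_ut^{1-4\alpha},\qquad\|n(t)-n(t')\|_2\le C_ut^{-2\alpha}.
\end{equation}
\end{prop}

We fix $T$, large in terms of the constants $C_u$, and put
\[
F(T)=\int_T^\infty t^{-2}\|v_y\|_2^2dt,\qquad\varepsilon_T=F(T)-F(2T)+T^{-1/10}.
\]
In the next two lemmas we regard $v$, $n$ and $U$ as functions of $s=t/T\in[1,2]$ and $z=\sqrt Ty$. Then
\begin{equation}\label{vz}
iv_s+\frac1{2s^2}v_{zz}=TUv+\frac1snv .
\end{equation}
The bound (\ref{a1}) and the inequality $\|v\|_\infty^3\le3\|v\|_4^2\|v_y\|_2$ give $n\le C_uT^{1/3}$ and $\|v_z\|_{L^2_z}\le C_uT^{1/4}$. Hence
\begin{equation}\label{crude}
n\le T^{3/8},\qquad\|v_z\|_{L^2_z}\le T^{3/8}.
\end{equation}

The potentials are concentrated near the points $z_k=c_k\sqrt T$. Let $d(z)$ be the distance to the set of these points. Let $\theta=\theta_0(\sqrt Td/R_0)$, where $\theta_0$ is smooth and nondecreasing, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. The set $\{\theta<1\}$ has measure at most $C_uT^{-1/2}$. We collect the kinetic energy and the errors due to the potentials in
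\begin{gather*}
{\mathfrak e}=|v_z|^2+T^{3/8}\Big(|\theta'||v||v_z|+1_{\{\theta>0\}}T|U|\big(n+d\,|v||v_z|\big)\Big),\\
\kappa(I)=\int_1^2\!\!\int_I{\mathfrak e}\,dzds .
\end{gather*}
Where $d=|z-z_k|$, we use the variable $\xi=s\sqrt T(z-z_k)$. There
\begin{gather*}
|\theta'|+1_{\{\theta>0\}}T|U|d\le C_u\sqrt T\jb\xi^{-3},\qquad 1_{\{\theta>0\}}|U|\le C_u\jb\xi^{-4},\\
n=t|u_k|^2,\qquad|v||v_z|\lesssim\sqrt T|u_k|\big(T|\pt_\xi u_k|+|\xi||u_k|\big),
\end{gather*}
and $dzds\le T^{-3/2}d\xi dt$. By (\ref{a2}) and the conservation of mass, the large bracket in ${\mathfrak e}$ has integral at most $C_u$. Therefore
\begin{equation}\label{kap}
\kappa(\rre)\lesssim T^{1/2}\varepsilon_T .
\end{equation}

Let $\Omega$ be a component of $\rre\setminus\{z_1,\dots,z_N\}$. For a bounded interval $Q\subset\Omega$, let $Q^*$ be the intersection of $\Omega$ with the concentric interval of twice the length. We put
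\[
\M(Q)=\sup_{1\le s\le2}\int_Qn\,dz,\qquad
[f]_Q=\int_1^2\!\!\int_Q\omega(s)\theta(z)f\,dzds,
\]
where $\omega(s)=2\sin^2\pi s$.

\begin{lem}\label{equi}
Let $Q\subset\Omega$ have length $\ell\ge1$, and suppose that $\M(Q^*)\lesssim\ell^3$. Then there is a number $m$ with $0\le m\lesssim\ell^2$ such that
\begin{align}
[(n-m)^2(n+m)]_Q&\lesssim\ell^2\kappa(Q^*),\label{e1}\\
[(n-m)^2]_Q&\lesssim\ell^4\kappa(Q^*),\label{e2}\\
\sup_s\int_Q\theta n\,dz&\lesssim\ell m+\sqrt{\ell\kappa(Q^*)}.\label{e3}
\end{align}
\end{lem}

The proof is postponed to the Appendix. By patching these local constants together we approximate $n$ by a function independent of time.

\begin{lem}\label{phi}
There is $\varphi\in L^2(\rre)$, Lipschitz on each component $\Omega$, such that $0\le\varphi\lesssim T^{3/8}$ and
\[
\int_1^2\!\!\int\omega(n-\varphi)^2dzds+\int\big(\varphi(\varphi')^2+(\varphi')^4\big)dz\lesssim T^{1/2}\varepsilon_T .
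\]
Here $\varphi'$ is the pointwise derivative, which ignores the jumps at the points $z_k$.
\end{lem}

\noindent
{\bf Proof of Lemma \ref{phi}.}
We work on one component $\Omega$.

\emph{Step 1: the partition.}
Call an interval $I\subset\Omega$ heavy if $|I|\ge1$ and $\M(I)\ge|I|^3$. By (\ref{crude}), a heavy interval has length at most $T^{3/16}$, which is much smaller than $|\Omega|$. The function
\[
\sigma(z)=\max\Big\{1,\ \sup_{I\text{ heavy}}\Big(|I|-\frac1{100}\dist(z,I)\Big)\Big\}
\]
has Lipschitz constant $1/100$, and $1\le\sigma\le T^{3/16}$. An interval which contains $z$ and is longer than $\sigma(z)$ is not heavy. Enlarging $I$ if necessary, we get
\begin{equation}\label{mass}
\M(I)\lesssim(|I|+\sigma(z))^3\qquad\text{for }z\in I\subset\Omega .
\end{equation}

Divide $\Omega$ into consecutive intervals $Q_i$ with $1\le\int_{Q_i}dz/\sigma\le2$. Let $\ell_i=|Q_i|\ge1$, and let $P_i$ be the union of $Q_i$ and its neighbors. Then $\sigma$ is comparable to $\ell_i$ on $P_i^*$, and the intervals $P_i^*$ have bounded overlap. By (\ref{mass}), Lemma \ref{equi} applies to $P_i$. Let $m_i$ be the resulting number, and put $\Delta_i=[(n-m_i)^2]_{P_i}$. We claim that
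\begin{equation}\label{sum}
\sum_i\Delta_i\lesssim\kappa(\Omega).
\end{equation}

Call $i$ light if $\ell_i\ge10$ and $m_i<\delta\ell_i^2$, where $\delta>0$ is an absolute constant chosen in Step 2. If $i$ is not light, then (\ref{e1}) or (\ref{e2}) gives $\Delta_i\lesssim\kappa(P_i^*)$. For every $i$,
\[
(n-m_i)^2\le\ell_i^{-2}(n-m_i)^2(n+m_i)+\ell_i^4,
\]
so that $\Delta_i\lesssim\kappa(P_i^*)+\ell_i^5$. Thus (\ref{sum}) follows from
\begin{equation}\label{light}
\sum_{i\text{ light}}\ell_i^5\lesssim\kappa(\Omega).
\end{equation}

\emph{Step 2: proof of (\ref{light}).}
Let $i$ be light and $z\in Q_i$. Then $\sigma(z)>1$, so there is a heavy interval $I$ whose length $L$ satisfies $\sigma(z)\le2L$ and $\dist(z,I)\le100L$. Let $P$ be the convex hull of $I\cup P_i$. Then $L\le|P|\lesssim L$, and $\sigma\lesssim L$ on $P^*$. We show that
\begin{equation}\label{act}
\kappa(P^*)\ge\delta L^5 .
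\end{equation}

Suppose that (\ref{act}) fails. Lemma \ref{equi} applies to $P$ and gives a number $m$. Since $I$ is heavy and $\int(1-\theta)n\,dz\le1/2$, we have $\sup_s\int_P\theta n\,dz\ge L^3/2$. For small $\delta$, (\ref{e3}) therefore gives $m\gtrsim L^2$, and then (\ref{e1}) gives $[(n-m)^2]_P\lesssim\delta L^5$. Let $0<\eta<1$, and assume that $\delta/\eta$ is small. By the Cauchy-Schwarz inequality,
\begin{equation}\label{low}
[n]_{P'}\gtrsim|P'|L^2
\end{equation}
for every interval $P'\subset P$ with $|P'|\ge\max(1,\eta L)$. The constant here does not depend on $\eta$ or $\delta$.

If $\ell_i\le\eta L$, we take $P'\supset Q_i$ of length $\eta L$. Then (\ref{mass}) gives $[n]_{P'}\lesssim\eta^2|P'|L^2$, which contradicts (\ref{low}) once $\eta$ is fixed small enough. If $\ell_i>\eta L$, we take $P'=P_i$. Since $P_i^*\subset P^*$ and $i$ is light, (\ref{e3}) gives
\[
[n]_{P_i}\lesssim\big(\delta+\sqrt{\delta/\eta}\big)\ell_iL^2 .
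\]
This contradicts (\ref{low}) once $\delta$ is fixed small enough. So (\ref{act}) holds.

Each light $Q_i$ therefore lies in an interval $P^*$ with $\int_{P^*}\sigma^4dz\lesssim\kappa(P^*)$. Every finite family of intervals has a subfamily with the same union and with overlap at most two. Since $\ell_i^5\lesssim\int_{Q_i}\sigma^4dz$, we obtain (\ref{light}).

\emph{Step 3: definition of $\varphi$.}
Let $\varphi$ equal $m_i$ at the center of $Q_i$. Let it be linear between consecutive centers, and constant between an endpoint of $\Omega$ and the nearest center. On $Q_i$ we have $0\le\varphi\lesssim\ell_i^2$ and $|\varphi'|\lesssim\ell_i$. Since $Q_i\subset P_i\cap P_{i+1}$, we also have $\ell_i|m_i-m_{i+1}|^2\lesssim\Delta_i+\Delta_{i+1}$. By (\ref{sum}),
\[
[(n-\varphi)^2]_\Omega+\int_\Omega\big(\varphi(\varphi')^2+(\varphi')^4\big)dz\lesssim\sum_i\Delta_i\lesssim\kappa(\Omega).
\]
We sum over the components and use (\ref{kap}). The remaining term $\int(1-\theta)(n-\varphi)^2dz$ is at most $C_uT^{1/4}\le T^{1/2}\varepsilon_T$. Finally, $\varphi\in L^2$ because $n\in L^2$. $\qquad\qed$

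\vskip3mm
\noindent
{\bf Proof of Proposition \ref{rate}.}
We return to the variables $(t,y)$. Put $\Phi(y)=\varphi(\sqrt Ty)$ and
\[
{\mathcal R}(t)=D(t)+\|n(t)-\Phi\|_2^2=G(t)-2\int\Phi n\,dy+\|\Phi\|_2^2 .
\]
By Lemma \ref{phi} and (\ref{a2}), $\int_1^2\omega(s){\mathcal R}(Ts)ds\lesssim\varepsilon_T$. Hence ${\mathcal R}(t_1)\lesssim\varepsilon_T$ for some $t_1\in[T,2T]$. Lemma \ref{phi} also gives
\begin{equation}\label{Phi}
\int\big(\Phi(\Phi')^2+T^{-1}(\Phi')^4\big)dy\lesssim T\varepsilon_T .
\end{equation}

Let $M_k(t)=\int_{c_k}^\infty n\,dy=\int_0^\infty|u_k|^2d\xi$. The continuity equation $n_t+t^{-2}\pt_y\im(\bar vv_y)=0$ gives
\[
\frac d{dt}\int\Phi n\,dy=t^{-2}\int\Phi'\im(\bar vv_y)dy+\sum_k\big(\Phi(c_k+)-\Phi(c_k-)\big)M_k'(t).
\]
Replace the sharp cutoff in $M_k$ by a linear ramp on $0\le\xi\le1$. This changes $M_k$ by at most $\|u\|_\infty^2\le C_ut^{-1/2}$, and the derivative of the new quantity is $\int_0^1j_kd\xi$. By (\ref{a2}), $|M_k(t_2)-M_k(t_1)|\le C_uT^{-1/2}$ for all $t_2\ge t_1$. The jumps of $\Phi$ are $O(T^{3/8})$. Thus (\ref{a3}) yields
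\[
{\mathcal R}(t_2)+\int_{t_1}^{t_2}\|v_y\|_2^2\frac{dt}{t^2}
\le{\mathcal R}(t_1)+C_uT^{-1/8}+\int_{t_1}^{t_2}\!\!\int2|\Phi'||v||v_y|\,dy\frac{dt}{t^2}.
\]
We estimate the last integrand by
\[
\frac12|v_y|^2+2(\Phi')^2n\le\frac12|v_y|^2+2\Phi(\Phi')^2+T^{-1}(\Phi')^4+T(n-\Phi)^2 .
\]
Using (\ref{Phi}) and $D\ge0$, we get
\[
{\mathcal R}(t_2)+\frac12\int_{t_1}^{t_2}\|v_y\|_2^2\frac{dt}{t^2}\le C\varepsilon_T+\int_{t_1}^{t_2}\frac T{t^2}{\mathcal R}(t)\,dt .
\]
Since $\int_T^\infty Tt^{-2}dt=1$, Gronwall's inequality gives
\begin{equation}\label{hole}
\sup_{t\ge2T}{\mathcal R}(t)+F(2T)\le C_0\big(F(T)-F(2T)+T^{-1/10}\big)
\end{equation}
for all large $T$, with an absolute constant $C_0$. In particular,
\[
F(2T)\le\frac{C_0}{1+C_0}F(T)+T^{-1/10}.
\]
Choose $\alpha>0$ with $4\alpha<\min\{1/10,\log_2(1+1/C_0)\}$. Iteration and (\ref{a1}) give $F(T)\le C_uT^{-4\alpha}$. Then (\ref{hole}) and Lemma \ref{pc} imply (\ref{rt}) for large $t$. For the remaining $t$, (\ref{rt}) follows from (\ref{a1}). $\qquad\qed$

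\section{Construction of the Final State}

\noindent
{\bf Proof of Theorem \ref{main}.}
We first derive two more estimates for smooth solutions. The continuity equation and (\ref{a1}) give
\[
\Big|\frac d{dt}\|yv\|_2\Big|\le t^{-2}\|v_y\|_2\le C_ut^{-3/2}.
\]
So $t^{-1}\|xu\|_2=\|yv\|_2\le C_u$. Since $\|\pt_xu\|_2\le t^{-1}(\|Ju\|_2+\|xu\|_2)$, we obtain (\ref{bd}).

Next we show that for $t_0\le T\le t\le2T$,
\begin{equation}\label{ph}
\big\|v(t)-v(T)e^{-in(T)\log(t/T)}\big\|_2\le C_uT^{-\alpha}.
\end{equation}
Let $\eta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
g(t)=\eta(T^{-\alpha}|v(T)|)\,v(T)\,e^{-in(T)\log(t/T)}.
\]
Removing the factor $\eta$ changes $g$ by at most $T^{-\alpha}\|v(T)\|_4^2$ in $L^2$. Also $|g|\le2T^\alpha$ and $|g_y|\lesssim T^{2\alpha}|v_y(T)|$. The $L^2$ norms of $v$ and $g$ are constant in $t$, so (\ref{v}) gives
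\begin{multline*}
\Big|\frac d{dt}\|v-g\|_2^2\Big|\le t^{-2}\|v_y\|_2\|g_y\|_2+4T^\alpha\int|U||v|\,dy\\
+\frac2t\|n(t)-n(T)\|_2\|v\|_4\|g\|_4 .
\end{multline*}
By Proposition \ref{rate}, the first and third terms have integral at most $C_uT^{-2\alpha}$ over $[T,2T]$. Since $\int|U|dy\le C_u/t$, the Cauchy-Schwarz inequality and (\ref{a2}) bound the integral of the second term by $C_uT^{\alpha-1/4}$. This proves (\ref{ph}).

Now let the $V_k$ be general admissible measures and let $u_0\in\Sigma$. We approximate each $V=V_k$ as follows. Keep $w$ on $(-\infty,x_0-2\epsilon)$, extend it by the constant $\gamma/2$, mollify at scale $\epsilon$, and restrict the result to $x<x_0$. Do the same for $x>x_0$ with the constant $-\gamma/2$. This defines $w^\epsilon$ with $(x-x_0)w^\epsilon\le0$, and we set
\[
2V^\epsilon=(w^\epsilon)'+(w^\epsilon)^2+\gamma\delta_{x_0}.
\]
The jump of $w^\epsilon$ cancels the delta, and $2V^\epsilon=\gamma^2/4$ near $x_0$. So $V^\epsilon$ is smooth and admissible, with the parameters of Section 2 uniform in $\epsilon$, and $V^\epsilon\to V$ weakly as measures.

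Choose Schwartz data converging to $u_0$ in $\Sigma$. The corresponding solutions $u^\epsilon$ satisfy (\ref{bd}), (\ref{rt}) and (\ref{ph}) uniformly, and $\pt_tu^\epsilon$ is bounded in $H^{-1}$. A subsequence therefore converges locally uniformly in $(t,x)$, and in $C([t_0,t_1];L^2\cap L^4)$ for every $t_1$. The limit $u$ solves (\ref{NLS}) and satisfies the same three estimates.

If $u$ and $\tilde u$ are two solutions in the class of the theorem, their time derivatives lie in $L^\infty_{loc}H^{-1}$. As the potential is real,
\[
\frac d{dt}\|u-\tilde u\|_2^2\lesssim(\|u\|_\infty^2+\|\tilde u\|_\infty^2)\|u-\tilde u\|_2^2 .
\]
This gives uniqueness of the solution.

By (\ref{rt}), there is $n_\infty\in L^2$ with $\|n(t)-n_\infty\|_2\le C_ut^{-2\alpha}$. Put $b(t)=v(t)e^{in_\infty\log t}$. From (\ref{ph}) and $|e^{ia}-1|\le\sqrt{2|a|}$ we obtain, for $T\le t\le2T$,
\[
\|b(t)-b(T)\|_2\le C_uT^{-\alpha}+\sqrt2\,\|v(T)\|_4\|n(T)-n_\infty\|_2^{1/2}\le C_uT^{-\alpha}.
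\]
Summing over dyadic intervals, we find $W\in L^2$ with $\|b(t)-W\|_2\le C_ut^{-\alpha}$. Since $|b|^2=n$, we have $|W|^2=n_\infty$, and so $W\in L^4$. Thus
\[
\big\|v(t)-We^{-i|W|^2\log t}\big\|_2\le C_ut^{-\alpha},
\]
which is (\ref{ac}). This relation determines first $|W|$ and then $W$. $\qquad\qed$

\vskip3mm
\noindent
{\bf Proof of Theorem \ref{static}.}
Let $I$ be the interval in (ii), and let $I=\emptyset$ in (i). Let $f_\pm$ be the solutions of $f''=2Vf$ with $f_\pm\to1$ as $x\to\pm\infty$. Then $f_\pm'=O(|x|^{-3})$ as $x\to\pm\infty$. In case (i), $H\ge0$ and $f_-$ is convex and not constant, so there is no zero resonance.

Suppose that $H$ has no negative eigenvalue. By Sturm's oscillation theorem, $f_\pm>0$. The Wronskian ${\mathcal W}=f_-'f_+-f_-f_+'$ is not zero, since there is no resonance. It is positive, since $f_-(x)/x\to{\mathcal W}$ as $x\to+\infty$. We claim that there is $x_0$ such that
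\begin{equation}\label{uni}
f_-'\ge0\quad\text{on }(-\infty,x_0),\qquad f_+'\le0\quad\text{on }(x_0,\infty).
\end{equation}

By convexity, $f_-'\ge0$ to the left of $I$ and $f_+'\le0$ to the right of $I$. If $I$ is empty, both inequalities hold everywhere. If $f_-'\ge0$ everywhere, any $x_0$ to the right of $I$ will do. Otherwise let $x_0=\inf\{x;\ f_-'(x+)<0\}\ge\inf I$. Then $f_-'(x_0+)\le0$, and ${\mathcal W}>0$ gives $f_+'(x_0+)<0$. Since $f_+$ is concave on $I$, (\ref{uni}) follows.

Put $w=f_-'/f_-$ for $x<x_0$ and $w=f_+'/f_+$ for $x>x_0$. Then (\ref{adm}) holds with $\gamma={\mathcal W}/(f_-f_+)(x_0)>0$, so $V$ is admissible. The equation is autonomous, so Theorem \ref{main} and a translation in time give a solution on $[0,\infty)$ which is locally bounded in $\Sigma$. A second application, with the datum $u(T_0)$, gives (\ref{bd}) and (\ref{ac}).

Suppose finally that $H$ has an eigenvalue $-E<0$, and fix $0<\nu<E$. The functional $((H+\nu)f,f)+\frac12\|f\|_4^4$ is weakly lower semicontinuous on $H^1$ and takes negative values. It is coercive because $\|f\|_\infty^3\le3\|f\|_4^2\|f'\|_2$. Hence it has a minimizer $f\ne0$. This function solves $(H+\nu)f+|f|^2f=0$ and decays exponentially. The solution $e^{i\nu t}f$ has data in $\Sigma$. It does not satisfy (\ref{ac}), because $u_{ap}(t)\to0$ in $L^2_{loc}$. $\qquad\qed$

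\section{Appendix}

It remains to prove Lemma \ref{equi}. Let $\chi_0$ be smooth, equal to $1$ on $Q$, supported in the concentric double of $Q$, and monotone on each side of $Q$, with $|\chi_0'|\lesssim1/\ell$. Then $\chi=\chi_0\theta1_\Omega$ is smooth and vanishes outside $Q^*$. It is first nondecreasing and then nonincreasing, and $\ell/2\le\int\chi\le2\ell$. Put
\[
\bar n(s)=\frac{\int\chi n\,dz}{\int\chi\,dz}\lesssim\ell^2,\qquad
\psi(s,z)=\int_{-\infty}^z\chi(n-\bar n),\qquad j=\im(\bar vv_z).
\]
The function $\psi$ vanishes where $\chi$ does. We use the following functions of $s$:
\begin{gather*}
X=\int\chi(n-\bar n)^2(n+\bar n)dz,\qquad E=\int_{Q^*}{\mathfrak e}\,dz,\\
p=\int_{Q^*}|v||v_z|dz,\qquad q=\int|\chi'||v||v_z|dz .
\end{gather*}
The hypothesis on $\M(Q^*)$, the bound (\ref{crude}) and the definition of ${\mathfrak e}$ give
\begin{equation}\label{pq}
p\lesssim\ell^{3/2}\min(E^{1/2},T^{3/8}),\qquad q\lesssim\frac p\ell+T^{-3/8}E,\qquad pq\lesssim\ell^2E .
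\end{equation}
Moreover $|n-\bar n|\le2p$ on $Q^*$.

Equation (\ref{vz}) implies
\[
n_s+\frac{j_z}{s^2}=0,\qquad
j_s+\pt_z\Big(\frac{|v_z|^2}{s^2}-\frac{n_{zz}}{4s^2}+\frac{n^2}{2s}\Big)=-TU_zn .
\]
Therefore
\begin{align*}
\frac d{ds}\int\psi j
&=\int\psi_sj+\frac1{s^2}\int\psi_z|v_z|^2+\frac1{4s^2}\int\psi_{zz}n_z
+\frac1{2s}\int\psi_zn^2+\int TU(\psi n)_z\\
&=I_1+I_2+I_3+I_4+I_5 .
\end{align*}
The continuity equation gives $|\bar n'|\lesssim q/\ell$ and $\psi_s=-s^{-2}\chi j+O(q)$. Since $j^2\le n|v_z|^2$,
\[
I_1+I_2\ge\frac1{s^2}\int\chi\big(n|v_z|^2-j^2\big)-\bar nE-Cpq\ge-C\ell^2E .
\]
Next,
\[
4s^2I_3=\int\chi n_z^2+\int\chi'(n-\bar n)n_z\ge-4pq .
\]
Because $\int\chi(n-\bar n)=0$, we have $I_4=X/2s$. By (\ref{crude}), $|\psi_z|\le T^{3/8}$. As $\psi$ vanishes at every $z_k$, it follows that $|\psi|\le T^{3/8}d$. Hence $|I_5|\le2E$. Altogether,
\begin{equation}\label{mor}
\frac d{ds}\int\psi j\ge\frac14X-C\ell^2E .
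\end{equation}

To bound $\psi$, we integrate $\psi_z$ from the left where $\chi$ is nondecreasing, and from the right where it is nonincreasing. This gives
\[
|\psi(z)|^2\le2\ell\chi(z)\int\chi(n-\bar n)^2 .
\]
Also $\int\sqrt\chi|j|\le(2\ell\bar nE)^{1/2}$. Thus $|\int\psi j|\le2\ell\sqrt{XE}$. We multiply (\ref{mor}) by $\omega$ and integrate by parts. Since $\omega$ vanishes at $s=1,2$ and $|\omega'|\lesssim\sqrt\omega$,
\[
\int_1^2\omega X\,ds\lesssim\ell^2\kappa(Q^*)+\ell\int_1^2\sqrt{\omega XE}\,ds .
\]
By the Cauchy-Schwarz inequality,
\begin{equation}\label{X}
\int_1^2\omega X\,ds\lesssim\ell^2\kappa(Q^*).
\end{equation}

We take $m=\bar n(1)$ and put $\tau=\sup_s|\bar n(s)-m|$. From $|\bar n'|\lesssim q/\ell$ and (\ref{pq}),
\[
\tau\lesssim\Big(\frac{\kappa(Q^*)}\ell\Big)^{1/2}+T^{-3/8}\frac{\kappa(Q^*)}\ell .
\]
We also have $\tau\le T^{3/8}$. Whichever of the two terms is larger, it follows that $\ell\tau^2\lesssim\kappa(Q^*)$. This gives (\ref{e3}) at once. Together with $|n-\bar n|\le2p$ and (\ref{pq}), it gives (\ref{e2}). For $a,b\ge0$ the quantities $(a-b)^2(a+b)$ and $(a^{3/2}-b^{3/2})^2$ are comparable, and $|\bar n^{3/2}-m^{3/2}|\lesssim\ell\tau$. So (\ref{e1}) follows from (\ref{X}) and the triangle inequality. $\qquad\qed$

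\end{document}
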